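\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\negl}{O(n^{-\infty})}
\renewcommand{\Im}{\operatorname{Im}}

\title{Extreme gaps of $\beta$-ensembles at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limit laws of the smallest and the largest gaps of $\beta$-ensembles for every $\beta>0$, on the circle and for regular one-cut potentials on the line. Both families converge to Poisson processes, and all normalizing constants are explicit. In particular the largest bulk gap has Gumbel fluctuations. This covers the GOE, and hence real symmetric Wigner matrices. We also obtain uniform asymptotics for the probability of an empty arc, which give the Widom--Dyson constant of the $\Sine$ process for every $\beta$.
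\end{abstract}

\maketitle

\section{Introduction}

How close do two of the $n$ particles of a log-gas come, and how long is the longest interval that they leave empty? At inverse temperature $\beta=2$ the particles form a determinantal process. Building on work of Vinson \cite{Vin} and Soshnikov \cite{Sos}, Ben Arous and Bourgade \cite{BB} used this structure to prove that the smallest gaps of the CUE and the GUE have a Poisson limit on the scale $n^{-4/3}$. They also found the first-order size of the largest gaps, a constant times $\sqrt{\log n}/n$. This paper gives the limit laws of both extremes for every $\beta>0$.

For the smallest gaps, Feng and Wei \cite{FW1} treated the circular ensembles with integer $\beta$. On the line, the GOE and the GSE were treated in \cite{FTW,FLY}, and non-Gaussian potentials with $\beta=2$ in \cite{FG}. For the largest gaps, Feng and Wei \cite{FW2} proved Gumbel fluctuations for the CUE and the GUE. Charlier \cite{Cha} extended this to unitary-invariant ensembles, including multi-cut ones, which we do not consider. To our knowledge, no limit law for the largest gap was known for any $\beta\neq2$. The comparison theorems of Bourgade \cite{Bou} and of Landon, Lopatto and Marcinek \cite{LLM} reduce Wigner matrices to the Gaussian case, and \cite{LLM} lists the GOE and general $\beta$-ensembles as open problems.

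One expects extreme gaps to behave as if the spacings were independent. To prove this for the largest gaps, one needs the probability of an empty interval up to a factor $1+o(1)$, in a regime where it is about $1/n$. One also needs to show that such rare events decouple. For $\beta=2$ the first step rests on asymptotics of Toeplitz determinants \cite{Kra,DIKZ}, and the second on determinantal inequalities. For general $\beta$, Valk\'o and Vir\'ag \cite{VV2} found the large gap asymptotics of the limiting process $\Sine$, up to an undetermined constant factor. That constant was known for $\beta=1,2,4$ \cite{Kra,Eh1,DIKZ,Eh2}.

We use integration by parts for both steps. Given an empty interval, we write the loop equations at its center. They involve only a few power sums of the inverse distances to the particles, and four of the equations determine the sums we need up to bounded fluctuations. This gives the logarithmic derivative of the gap probability with an integrable error. The computation is unaffected if the law is tilted by a functional of distant gaps, which yields the decoupling.

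Several ingredients are borrowed. Testing a loop equation against powers of itself to get moment bounds is the method of Bourgade, Mody and Pain \cite{BMP}; see \cite{BH} for other uses of microscopic loop equations. Finding the constant by integrating a differential identity from an almost full arc is the strategy of Deift, Its, Krasovsky and Zhou \cite{DIKZ}. Viewing a small gap as a particle of charge two is the starting point of \cite{FW1}.

We state the results for the circle, then for the line, and end the introduction with Wigner matrices. Small gaps are treated in Section~\ref{sec:small} and large gaps in Section~\ref{sec:large}. Throughout, $\beta>0$ is fixed and
\[
b=\frac\beta2,\qquad \gamma=\frac14\Big(b+\frac1b-3\Big),\qquad
K_\beta=\frac{(\pi\beta)^\beta\,\Gamma(1+b)^3}{\Gamma(1+2b)\,\Gamma(1+3b)}.
\]
Convergence of point processes means convergence in law for the vague topology.

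\subsection{The circular ensemble}
Consider $n$ points of $\TT=\RR/2\pi\mathbb Z$ with density proportional to $\prod_{j<k}|e^{\ii\lambda_j}-e^{\ii\lambda_k}|^\beta$. List them in cyclic order, and let $g_i$ be the length of the arc from $\lambda_i$ to $\lambda_{i+1}$.

\begin{theorem}\label{thm:smallC}
The process $\sum_i\delta_{(\lambda_i,\,n^{(\beta+2)/(\beta+1)}g_i)}$ converges to the Poisson process on $\TT\times[0,\infty)$ with intensity $K_\beta(2\pi)^{-\beta-2}u^\beta\dd x\dd u$.
\end{theorem}

The largest gaps involve a further constant. With $\gamma_{\rm E}$ denoting Euler's constant, put
\begin{align*}
a_\beta&=b\Big(\frac1{12}-\zeta'(-1)\Big)+\frac{\gamma_{\rm E}}{12b}-\frac{\log(2\pi b^2)}4
+\int_0^\infty\Big(\frac1{e^t-1}-\frac1t+\frac12-\frac t{12}\Big)\frac{\dd t}{t(e^{bt}-1)},\\
c_\beta&=3a_\beta-\Big(1+\frac{13\gamma}3\Big)\log2 .
\end{align*}
Let $D_n(\alpha)$ be the probability that a given arc of length $2\alpha$ contains no point.

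\begin{theorem}\label{thm:arc}
Uniformly in $n\ge2$ and $\alpha\in(0,\pi)$ with $n\sin(\alpha/2)\ge1$,
\begin{multline}\label{eq:arc}
\log D_n(\alpha)=bn^2\log\cos\frac\alpha2+(b-1)\,n\operatorname{artanh}\Big(\sin\frac\alpha2\Big)
+\gamma\log\Big(n\sin\frac\alpha2\Big)+c_\beta\\
+O\Big(\frac1{n\sin(\alpha/2)}+\frac{\log n}n\Big).
\end{multline}
Consequently, for $\Lambda\geq1$, the $\Sine$ process of unit density leaves a given interval of length $2\Lambda/\pi$ empty with probability $\exp(\mathcal E(\Lambda)+O(1/\Lambda))$, where
\[
\mathcal E(\Lambda)=-\frac b2\Lambda^2+(b-1)\Lambda+\gamma\log\Lambda+c_\beta .
\]
\end{theorem}

For $\beta=2$, comparing \eqref{eq:An} below with the expansion of the Barnes $G$-function gives $a_2=\zeta'(-1)$. Thus $c_2=3\zeta'(-1)+\frac1{12}\log2$ is the Widom--Dyson constant. For a fixed arc, partition function asymptotics are known at all temperatures \cite{CJV}. What is new in \eqref{eq:arc} is the uniformity down to microscopic gaps.

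The centering of the largest gaps is
\[
\omega_n=2\log n+\Big(1-\frac2\beta\Big)\sqrt{\beta\log n}+\frac{1+\gamma}2\log\frac{4\log n}\beta
+c_\beta+\log\frac{\pi\beta}4+\frac{(\beta-2)^2}{4\beta}.
\]

\begin{theorem}\label{thm:largeC}
Let $Y_i=\frac14\sqrt{\beta\log n}\;ng_i-\omega_n$. The process $\sum_i\delta_{(\lambda_i,Y_i)}$ converges to the Poisson process on $\TT\times(-\infty,\infty]$ with intensity $(2\pi)^{-1}e^{-y}\dd x\dd y$. In particular, the $k$th largest $Y_i$ converges in law to the distribution with density
\begin{equation}\label{eq:gumbel}
\frac1{(k-1)!}\,e^{-ky}e^{-e^{-y}}.
\end{equation}
\end{theorem}

The largest gap is therefore asymptotic to $8\sqrt{\beta^{-1}\log n}/n$. The second term of $\omega_n$ shifts it by $4(1-2/\beta)/n$, which is much more than its fluctuations. This term vanishes only at $\beta=2$, where we recover the result of \cite{FW2}.

\subsection{Ensembles on the line}
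Now let $\lambda_1<\dots<\lambda_n$ have density proportional to
\[
\prod_{j<k}|\lambda_j-\lambda_k|^\beta\,e^{-bn\sum_jV(\lambda_j)},
\]
and let $g_i=\lambda_{i+1}-\lambda_i$ for $i<n$. We assume that $V$ is \emph{regular}, in the following sense. It is smooth, and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Its equilibrium density $\rho$ is supported on one interval $[a_-,a_+]$, where $\rho(x)/\sqrt{(x-a_-)(a_+-x)}$ is bounded away from $0$. Finally, $V(x)-2\int\log|x-y|\rho(y)\dd y$ is strictly larger off this interval than on it. The Gaussian ensemble is the case $V(x)=x^2/2$, with $\rho(x)=\sqrt{4-x^2}/(2\pi)$.

\begin{theorem}\label{thm:smallL}
The process $\sum_i\delta_{(\lambda_i,\,n^{(\beta+2)/(\beta+1)}g_i)}$ converges to the Poisson process on $[-\infty,\infty]\times[0,\infty)$ with intensity $K_\beta\,\rho(x)^{\beta+2}u^\beta\dd x\dd u$.
\end{theorem}

Counting the points in $I\times[0,u]$ gives the order statistics. The next statement also holds on the circle, with $\rho=1/(2\pi)$.

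\begin{cor}
Let $I$ be an interval, bounded or not, with $\int_I\rho>0$. Let $t_k$ be the $k$th smallest $g_i$ with $\lambda_i\in I$. Then $\big(\frac{K_\beta}{\beta+1}n^{\beta+2}\int_I\rho^{\beta+2}\big)^{1/(\beta+1)}t_k$ converges in law to the distribution with density $\frac{\beta+1}{(k-1)!}u^{k(\beta+1)-1}e^{-u^{\beta+1}}$.
\end{cor}

For the largest gaps, let $I\subset(a_-,a_+)$ be a compact interval with nonempty interior, and put
\[
\rho_*=\min_I\rho,\qquad \Theta_n=\rho_*\int_I n^{1-\rho(x)^2/\rho_*^2}\dd x .
\]

\begin{theorem}\label{thm:largeL}
Let $Y_i=\frac\pi2\sqrt{\beta\log n}\;n\rho_*g_i-\omega_n-\log\Theta_n$. The process $\sum_{\lambda_i\in I}\delta_{Y_i}$ converges to the Poisson process on $(-\infty,\infty]$ with intensity $e^{-y}\dd y$. In particular, its $k$th largest point has limiting density \eqref{eq:gumbel}.
\end{theorem}

Nothing is assumed about how $\rho$ attains its minimum. In the Gaussian case, with $x_*=\max_I|x|$, Laplace's method gives
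\[
\Theta_n\sim \frac{\nu\,(4-x_*^2)^{3/2}}{4\pi x_*\log n},
\]
where $\nu=2$ if $I=-I$ and $\nu=1$ otherwise.

\subsection{Real symmetric Wigner matrices}
A real generalized Wigner matrix is a symmetric matrix with independent centered entries on and above the diagonal. The variances are of order $1/n$ and sum to $1$ in each row, and each moment of the standardized entries is uniformly bounded.

\begin{cor}
Theorem~\ref{thm:largeL}, with $\beta=1$ and $\rho$ the semicircle density, holds for the $k$th largest gap in $I$ of a real generalized Wigner matrix: the corresponding $Y_i$ has limiting density \eqref{eq:gumbel}.
\end{cor}

\begin{proof}
Let $\mathcal T$ be this gap multiplied by $n/\sqrt{\log n}$. By \cite[Corollary 2.6]{LLM}, for smooth $\varphi$ the value of $\E\varphi(\mathcal T)$ differs from its GOE value by at most $Cn^{-c}\max_{j\le3}\|\varphi^{(j)}\|_\infty$. The variable $Y_i$ is an affine function of $\mathcal T$ with slope $O(\log n)$, so the GOE limit transfers.
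\end{proof}

\section{Small gaps}\label{sec:small}

\subsection{Convergence to Poisson point processes}
We prove convergence of Laplace functionals by differentiating them.

\begin{lem}\label{lem:poisson}
Let $\varphi\geq0$ be integrable for a measure $\nu$. Let $S_n\ge0$ be random variables with bounded means, and put $L_n(t)=\E e^{-tS_n}$. If
\[
\E[S_ne^{-tS_n}]=L_n(t)\int\varphi e^{-t\varphi}\dd\nu+o(1)\qquad\text{for each }t\in[0,1],
\]
then $L_n(1)\to\exp(-\int(1-e^{-\varphi})\dd\nu)$.
\end{lem}

\begin{proof}
The function $L_n(t)\exp(\int(1-e^{-t\varphi})\dd\nu)$ equals $1$ at $t=0$. Its derivative is uniformly bounded and tends to $0$ pointwise.
\end{proof}

\subsection{The two models and their local averages}
We treat the circle and the line together. On the circle set $V=0$, $\rho=1/(2\pi)$ and $\|z\|=2|\sin(z/2)|$, and take differences of points in $(-\pi,\pi]$. On the line set $\|z\|=|z|$. The unordered points then have density
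\[
p(\lambda)=Z_n^{-1}\prod_{j<k}\|\lambda_j-\lambda_k\|^\beta e^{-bn\sum_jV(\lambda_j)}.
\]
The \emph{bulk} is $\TT$ or $(a_-,a_+)$. A quantity is \emph{negligible}, written $\negl$, if it is $O(n^{-A})$ for every $A$. Besides the integrals of Selberg and Morris \cite[Chapter 4]{For}, we use the following results.

\begin{enumerate}
\item[(I1)] On the line, the probability that some point lies outside a given neighborhood of $[a_-,a_+]$ is exponentially small \cite[Proposition 2.1]{BG}.

\item[(I2)] On the line, suppose that $V''$ is bounded below. Off an event of negligible probability, $|n^{-1}\sum_j\varphi(\lambda_j)-\int\varphi\rho|\le n^{-1/3}$ for all $1$-Lipschitz $\varphi$. This is a weak form of the rigidity estimate \cite[Theorem 2.4]{BEY}.

\item[(I3)] For the circular and Gaussian ensembles, if $x_n$ stays in a compact subset of the bulk, then $\sum_j\delta_{n\rho(x_n)(\lambda_j-x_n)}$ converges to the stationary process $\Sine$ of unit density \cite{KS,VV1,Nak}.

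\item[(I4)] An ensemble with regular potential can be coupled to the Gaussian ensemble $(\mu_j)$ so that, with probability tending to $1$,
\[
\lambda_j=T_0(\mu_j)+\frac{X_j}n+\frac{X'_j}{n^2},\qquad |X_j-X_k|\le C\sqrt n\log n\,|\mu_j-\mu_k|.
\]
Here $T_0$ is the smooth increasing map carrying the semicircle law to $\rho$. Moreover $\|X_j\|_{L^4}\le C\log n$, and the vector $X'$ has $L^2$ norm at most $C\sqrt n(\log n)^2$ \cite[Theorem 1.4]{BFG}.

\item[(I5)] $\Sine$ is the unique minimizer of an affine functional, the free energy, on stationary point processes \cite{EHL}. It is therefore extremal among them, that is, ergodic.
\end{enumerate}

Replace $V$ by $\vartheta V+(1-\vartheta)(C+\sqrt{1+x^2})$, where $\vartheta$ is a smooth cutoff equal to $1$ near $[a_-,a_+]$ and $C$ is large. The new potential is regular and has the same $\rho$. By (I1), the law changes by $o(1)$ in total variation. \emph{We therefore assume from now on that $V'$, $V''$ and $V'''$ are bounded.}

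Let $\chi(t)=0$ for $t\le0$, $\chi(t)=e^{1-1/t}$ for $0<t\le1$, and $\chi(t)=1$ for $t\ge1$. Distinguishing whether $t\ge(\log n)^{-2}$ or not, we see that
\begin{equation}\label{eq:chi}
0\le\chi'\le(\log n)^4\chi+\negl .
\end{equation}
The letter $E$ denotes a point in a fixed compact subset of the bulk, and all estimates are uniform in $E$. Set
\[
d_n=(\log n)^{-5},\qquad w_E(x)=\chi(1-|x-E|/d_n).
\]

\begin{lem}\label{lem:lln}
Let $\xi_x=\sum_j\delta_{n\rho(E)(\lambda_j-x)}$, extended periodically in the circular case. Let $\Phi$ be a bounded measurable function of configurations which is almost surely continuous at $\Sine$. Then
\[
\E\Big|\int w_E(x)\big(\Phi(\xi_x)-\E\Phi(\Sine)\big)\dd x\Big|=o(d_n).
\]
\end{lem}

\begin{proof}
Let $E=E_n$ be any sequence, and let $x$ be uniform in $J=[E-d_n,E+d_n]$, independent of the points. We claim that $\xi_x$ converges to $\Sine$. For the circular and Gaussian ensembles this follows from (I3).

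For a general potential, use (I4) and interpolate the $X_j$ linearly between the $\mu_j$. With probability tending to $1$ we obtain $\lambda_j=T(\mu_j)+O(n^{-5/4})$, for a random map $T$ with $|T-T_0|+|T'-T_0'|\le n^{-1/3}$. Given such a configuration, $T^{-1}(x)$ is within $o(1)$ in total variation of a uniform point of $T_0^{-1}(J)$. Near that interval, $\rho(E)T'$ equals the semicircle density up to a factor $1+o(1)$. The claim thus follows from the Gaussian case.

Let $\Phi_R$ be the average of $\Phi$ over the translations by $[0,R]$. It is also almost surely continuous, by stationarity and Fubini's theorem. Replacing $\Phi$ by $\Phi_R$ changes the integral in the statement by $O(R/n)$. Hence the upper limit of the left side divided by $d_n$ is at most $2\E|\Phi_R(\Sine)-\E\Phi(\Sine)|$. This tends to $0$ as $R\to\infty$, by (I5).
\end{proof}

Our vector fields are built from one function. For $h>0$, put
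\[
\eta(z)=\frac hz,\quad\sigma=0\quad\text{on the line};\qquad
\eta(z)=\frac h2\cot\frac z2,\quad\sigma=\frac h2\quad\text{on the circle}.
\]
Let $q=\eta^2+\sigma^2$. In both cases, and also for complex arguments,
\begin{equation}\label{eq:eta}
-h\eta'=q,\qquad \big(\eta(z_1)-\eta(z_2)\big)\,\eta(z_2-z_1)=\eta(z_1)\eta(z_2)+\sigma^2 .
\end{equation}
For real $z$, the derivative of $\log\|z\|$ is $\eta(z)/h$.

For a density $p$ and a vector field $Z$, put $\mathcal D=\operatorname{div}Z+Z\log p$. In the absence of a boundary, integration by parts reads $\int(\mathcal D\Phi+Z\Phi)p=0$. It is valid for all $\beta>0$, because our densities are absolutely continuous along coordinate lines and have integrable gradients.

\subsection{A particle of charge two}
Let $Q_n$ be the measure on pairs $(x,\lambda')$, with $\lambda'=(\lambda_1,\dots,\lambda_{n-2})$, whose density is
\[
\frac{n-1}{n^{\beta+1}Z_n}\,e^{-2bnV(x)}\prod_j\|\lambda_j-x\|^{2\beta}e^{-bnV(\lambda_j)}\prod_{j<k}\|\lambda_j-\lambda_k\|^\beta .
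\]
Let $M_n$ be its mass. Write $z_j=\lambda_j-x$ and
\[
J(u)=\prod_j\Big(1-\frac{\|u/(2n)\|^2}{\|z_j\|^2}\Big)_+^\beta .
\]
Let $x_i$ be the midpoint of the $i$th gap, and let $\lambda^{(i)}$ be the configuration with the two endpoints of that gap removed. If $\Xi(x,u,\lambda')\ge0$ is symmetric in $\lambda'$ and vanishes for $u>1$, then
\begin{equation}\label{eq:fuse}
\E\sum_i\Xi(x_i,ng_i,\lambda^{(i)})=(n+O(1))\int_0^1u^\beta\int\Xi(x,u,\lambda')J(u)\dd Q_n\dd u .
\end{equation}
Indeed, choose the two endpoints in $n(n-1)$ ways, write them as $x\pm g/2$ with $g=u/n$, and use
\[
\|z-g/2\|\,\|z+g/2\|=\big|\|z\|^2-\|g/2\|^2\big|,\qquad V(x+g/2)+V(x-g/2)=2V(x)+O(g^2).
\]
The positive parts in $J$ express that no point lies between the endpoints.

\begin{lem}\label{lem:fuse}
We have $M_n\le C$, and $\int(1-J(u))\dd Q_n\le Cu$ for $0\le u\le1$. In particular, $Q_n(\min_j|z_j|\le u/(2n))\le Cu$.
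\end{lem}

\begin{proof}
Write $\E_Q$ for expectation under $Q_n/M_n$, and take $h=1/n$. In this proof put $\eta_j=\eta(z_j-\ii h)$, $q_j=q(z_j-\ii h)$, $\eta_*=\eta(-\ii h)$ and $m=\sum_j\eta_j$. The explicit formulas give
\[
|\eta_j|+|\eta_*|\le C,\qquad |q_j|\asymp\frac{h^2}{z_j^2+h^2},\qquad |q_j|\le\Im\eta_j .
\]
Hence $\sum_j|q_j|\le|m|$.

\emph{Step 1: a bound on $m$.} Give $\lambda_j$ the complex velocity $-h\eta_j$, and $x$ the velocity $-h\eta_*$. By \eqref{eq:eta},
\[
\mathcal D=\sum_jq_j+b\sum_{j\ne k}(\eta_j\eta_k+\sigma^2)+2\beta\sum_j(\eta_j\eta_*+\sigma^2)+b\sum_jV'(\lambda_j)\eta_j+2bV'(x)\eta_* .
\]
Since $n\sigma\le1$ and $|(V'(\lambda_j)-V'(x))\eta_j|\le C/n$, we have $\mathcal D=bm^2+O(1+|m|)$. The derivative of $\bar m$ along the field is $\sum_j\bar q_j(\eta_j-\eta_*)=O(|m|)$. Integration by parts against $\bar m^2$ gives $\E_Q|m|^4\le C\E_Q(1+|m|^3)$. Thus $\E_Q|m|^4\le C$.

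\emph{Step 2: repulsion from $x$.} Keep $x$ fixed, and give $\lambda_j$ the velocity $hv(z_j)$, where $v(z)=\operatorname{sgn}(z)(1-|z|/h)_+$. The jump of $v$ contributes nothing, since the density vanishes at $z_j=0$. So $\E_Q\mathcal D=0$.

Call $j$ near if $|z_j|\le2h$, and far otherwise. The number $N$ of near indices is at most $C|m|$. The divergence and the potential contribute $O(N)$ to $\mathcal D$. Pairs of near indices contribute at least $-CN^2$, because $v(z)+z/h$ is nondecreasing. If $|z_j|\le h$ and $k$ is far, then $\eta(z_k-z_j)=\eta_k+O(|q_k|)$. The sum of this over far $k$ is $O(|m|)$, so mixed pairs contribute $O(N|m|)$. The remaining term of $\mathcal D$ is $2\beta\sum_jv(z_j)\eta(z_j)$, whose summands are nonnegative. Therefore
\[
\E_Q\sum_{|z_j|\le h/2}\frac h{|z_j|}\le C\,\E_Q(1+|m|^2)\le C .
\]

\emph{Step 3: conclusion.} We also have $\sum_{|z_j|>h/2}h^2/z_j^2\le C|m|$. Hence $X=(\sum_jh^2/z_j^2)^{1/2}$ satisfies $\E_QX\le C$. Since $1-J(u)\le\min(1,Cu^2X^2)\le CuX$, we get $\int(1-J(u))\dd Q_n\le CuM_n$. Finally take $\Xi=\one_{u\le u_0}$ in \eqref{eq:fuse}, with $u_0$ small and fixed. The left side is at most $n$ and the right side is at least $cnM_n$, so $M_n\le C$.
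\end{proof}

On the circle $M_n$ is explicit. Write $\Gamma_j=\Gamma(1+jb)$, so that $Z_n=(2\pi)^n\Gamma_n/\Gamma_1^n$. By Morris's integral, the mean of $\prod_j\|\lambda_j\|^{2\beta}$ in the ensemble with $n-2$ points is $\prod_{j=0}^{n-3}\Gamma_j\Gamma_{j+4}/\Gamma_{j+2}^2$. The product telescopes, and
\begin{equation}\label{eq:Mn}
M_n=\frac{n-1}{2\pi n^{\beta+1}}\,\frac{\Gamma_1^3\,\Gamma_{n+1}}{\Gamma_2\Gamma_3\Gamma_{n-1}}\longrightarrow\frac{K_\beta}{(2\pi)^{\beta+1}} .
\end{equation}

\subsection{Proof of Theorems \ref{thm:smallC} and \ref{thm:smallL}}
We may locate each gap at its midpoint. Let $\varphi\ge0$ be continuous on $\TT\times[0,\infty)$ or $[-\infty,\infty]\times[0,\infty)$, and vanish for $u\ge R$. Put $\eps_n=n^{-1/(\beta+1)}$. For any finite configuration, define
\[
S=\sum_i\varphi_i,\qquad\varphi_i=\varphi(x_i,ng_i/\eps_n).
\]
Let $L_n(t)=\E e^{-tS(\lambda)}$. Call a gap tiny if $ng_i\le R\eps_n$. By \eqref{eq:fuse} and Lemma~\ref{lem:fuse}, the number of tiny gaps has bounded mean, and so does $S$.

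We have $S(\lambda)=\varphi_i+S(\lambda^{(i)})$ for a tiny gap, unless a third point lies within $2R\eps_n/n$ of $x_i$. Hence \eqref{eq:fuse} and Lemma~\ref{lem:fuse} give
\[
\E[Se^{-tS}]=\int a(x)e^{-tS(\lambda')}\dd Q_n+o(1),\qquad a(x)=\int\varphi(x,u)e^{-t\varphi(x,u)}u^\beta\dd u .
\]
By Lemma~\ref{lem:poisson}, it remains to prove that for every continuous $a\ge0$ on $\TT$ or $[-\infty,\infty]$,
\begin{equation}\label{eq:goal}
\int a\,e^{-tS}\dd Q_n=L_n(t)K_\beta\int a\rho^{\beta+2}+o(1).
\end{equation}

We read the left side off the gaps shorter than $\eps/n$, with $\eps\in(0,1)$ fixed. These are numerous enough to obey a law of large numbers. Apply \eqref{eq:fuse} to $\Xi=a(x)u(\eps-u)_+e^{-tS(\lambda')}$ and divide by $n$. The right side becomes
\[
\frac{\eps^{\beta+3}}{(\beta+2)(\beta+3)}\Big(\int a\,e^{-tS}\dd Q_n+O(\eps)+o(1)\Big).
\]
On the left, $S(\lambda^{(i)})=S(\lambda)$ unless the $i$th gap or an adjacent gap is tiny. The left side is therefore
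\[
\E\Big[e^{-tS}\int a(x)\big(\eps-nG(x)\big)_+\dd x\Big]+o(1),
\]
where $G(x)$ is the length of the gap containing $x$.

Let $G_\infty$ be the length of the gap of $\Sine$ containing $0$, and put $\Pi(s)=\E(s-G_\infty)_+$. The inner integral converges in $L^1$ to $\int_{\rho>0}a\,\Pi(\eps\rho)/\rho$. For $a$ compactly supported in the bulk, this follows by integrating Lemma~\ref{lem:lln} over $E$. It extends to general $a$ because each gap contributes $O(1/n)$, and by (I2) only a small fraction of the points lie outside a large compact subset of the bulk. We have shown that
\begin{equation}\label{eq:epsbound}
\limsup_{n\to\infty}\Big|\int a\,e^{-tS}\dd Q_n-L_n(t)\frac{(\beta+2)(\beta+3)}{\eps^{\beta+3}}\int_{\rho>0}a\,\frac{\Pi(\eps\rho)}\rho\Big|\le C\eps .
\end{equation}
First take the circle, $a=1$ and $t=0$. Together with \eqref{eq:Mn}, this gives $(\beta+2)(\beta+3)\Pi(s)\sim K_\beta s^{\beta+3}$ as $s\to0$. Letting $\eps\to0$ in \eqref{eq:epsbound} now proves \eqref{eq:goal} in both models.\qed

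\section{Large gaps}\label{sec:large}

\subsection{Loop equations inside an empty interval}
To a half-length $\alpha$ we associate $h=\alpha$ on the line and $h=2\sin(\alpha/2)$ on the circle. With this choice $q(\pm\alpha)=1$. We put
\[
\Lambda=\pi n\rho(E)h,\qquad \kappa=\frac1b-1 .
\]
On the circle, $\sigma=\sin(\alpha/2)$ and $\Lambda=n\sigma$.

Write $z_j=\lambda_j-x$ and $\Omega=\{(x,\lambda):|z_j|\ge\alpha\text{ for all }j\}$. For a weight $W(x,\lambda)$ that does not depend on $\alpha$, let
\[
H=\int_\Omega W(x,\lambda)\,p(\lambda)\dd x\dd\lambda .
\]
We regard $H$ as a function of $\alpha$ or of $\Lambda$. We call $W$ \emph{admissible} if it is Lipschitz, is symmetric in $\lambda$, takes values in $[0,1]$, vanishes for $|x-E|\ge d_n$, and satisfies almost everywhere
\begin{equation}\label{eq:adm}
|\partial_xW|+\sum_j\min\Big(1,\frac1{n|z_j|}\Big)|\partial_{\lambda_j}W|\le n^{9/10}W+\negl .
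\end{equation}
For example, $w_E$ is admissible by \eqref{eq:chi}.

\begin{prop}\label{prop:pressure}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] the model is circular, $W=1$, $0<\alpha<\pi$ and $\Lambda\ge1$;
\item[(b)] $W$ is admissible, $1\le\Lambda\le\log n$, and $H\ge n^{-A}$, with $A$ fixed and $n$ large enough.
\end{enumerate}
Then, with an implied constant independent of $n$, $W$ and $A$,
\begin{equation}\label{eq:pressure}
-(1-\sigma^2)\Lambda\frac{\mathrm d}{\mathrm d\Lambda}\log H=b\Lambda^2+(1-b)\Lambda-\gamma(1-\sigma^2)+O(1/\Lambda).
\end{equation}
\end{prop}

We first derive the loop equations. Put $\eta_j=\eta(z_j)$ and $q_j=q(z_j)$, so that $|\eta_j|\le1$ and $0\le q_j\le1$ on $\Omega$. For a polynomial $f$ in the variable $\eta$, let $Z_f$ be the vector field that gives $\lambda_j$ the velocity $-h(f(\eta_j)-f(0))$ and $x$ the velocity $hf(0)$. Then $z_j$ has velocity $-hf(\eta_j)$, and $Z_f\eta_j=f(\eta_j)q_j$. Letting the center $x$ move allows the distant particles to stay almost at rest.

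Write $f[\cdot,\cdot]$ for the divided difference of $f$. By \eqref{eq:eta}, the quantity $\mathcal D_f=\operatorname{div}Z_f+Z_f\log p$ is
\begin{equation}\label{eq:Df}
\mathcal D_f=(1-b)\sum_jf'(\eta_j)q_j+b\sum_{j,k}f[\eta_j,\eta_k](\eta_j\eta_k+\sigma^2)+bnh\sum_jV'(\lambda_j)\big(f(\eta_j)-f(0)\big).
\end{equation}
Integration by parts in the coordinates $(x,z)$ gives
\begin{equation}\label{eq:ibp}
\int_\Omega(\mathcal D_f\Phi+Z_f\Phi)\,p=hf(\eta(\alpha))P_\Phi(\alpha)-hf(\eta(-\alpha))P_\Phi(-\alpha).
\end{equation}
Here $P_\Phi(e)$ is the sum over $j$ of the integrals of $\Phi p$ over the faces $\{z_j=e\}$ of $\Omega$. Note that $-\mathrm dH/\mathrm d\alpha=P_W(\alpha)+P_W(-\alpha)$.

Define
\begin{gather*}
m_0=\sum\eta_j+\tfrac12nhV'(x),\qquad m_1=\sum q_j,\qquad m_2=\sum\eta_jq_j,\\
m_3=\sum q_j^2,\qquad m_4=\sum\eta_jq_j^2,\qquad m_5=\sum q_j^3 .
\end{gather*}
On $\Omega$ all of these are $O(n)$, and
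\begin{equation}\label{eq:dom}
|m_k|\le m_1\qquad(2\le k\le5).
\end{equation}
For $f=q,\ \eta q,\ q^2,\ \eta q^2$, the expression $f[\eta_1,\eta_2](\eta_1\eta_2+\sigma^2)$ equals, respectively,
\begin{gather*}
\eta_1q_2+\eta_2q_1,\qquad q_1q_2+\eta_1\eta_2(q_1+q_2),\qquad(\eta_1q_2+\eta_2q_1)(q_1+q_2),\\
q_1q_2(q_1+q_2-\sigma^2)+\eta_1\eta_2(q_1^2+q_1q_2+q_2^2).
\end{gather*}
We therefore write $\mathcal D_f=b(T_f+e_f)$, where $T_f$ is linear in $f$, $T_1=0$, and
\begin{equation}\label{eq:T}
\begin{aligned}
T_\eta&=m_0^2+\Lambda^2+\kappa m_1,\\
T_q&=2m_0m_1+2\kappa m_2,\\
T_{\eta q}&=m_1^2+2m_0m_2+\kappa(3m_3-2\sigma^2m_1),\\
T_{q^2}&=2m_0m_3+2m_1m_2+4\kappa m_4,\\
T_{\eta q^2}&=2m_0m_4+2m_1m_3+m_2^2-\sigma^2m_1^2+\kappa(5m_5-4\sigma^2m_3).
\end{aligned}
\end{equation}

On the circle, \eqref{eq:Df} shows that $e_f=0$. On the line, assume $\Lambda\le\log n$, and insert $V'(\lambda_j)=V'(x)+z_jV'[\lambda_j,x]$ and $z_j\eta_j=h$ in \eqref{eq:Df}. For $f=\eta^k$ with $2\le k\le5$, we find
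\[
|e_f|=nh^2\Big|\sum_jV'[\lambda_j,x]\eta_j^{k-1}\Big|\le Cnh^2\sqrt{nm_1}.
\]
For $f=\eta$, we find
\[
e_\eta=nh^2\sum_jV'[\lambda_j,x]-\tfrac14n^2h^2V'(x)^2-\Lambda^2 .
\]
In the bulk, the equilibrium density satisfies the classical identity
\[
\pi^2\rho(x)^2=\int V'[y,x]\rho(y)\dd y-\tfrac14V'(x)^2 .
\]
So (I2) gives $e_\eta=O(\Lambda^2d_n)$ for $|x-E|\le d_n$. In both models, for such $x$ and off an event of negligible probability,
\begin{equation}\label{eq:err}
|e_f|\le C(\log n)^{-3}(1+m_1).
\end{equation}
On the exceptional event, $e_f=O(n)$.

\begin{proof}[Proof of Proposition \ref{prop:pressure}]
Let $\langle\cdot\rangle$ denote expectation under the probability measure $H^{-1}\one_\Omega Wp\dd x\dd\lambda$. Consider
\[
f_1=q-1,\qquad f_2=\eta(q-1),\qquad f_3=q^2-1,\qquad f_4=\eta(q^2-1),
\]
which vanish at $z=\pm\alpha$. Put $u_k=T_{f_k}$ and $U=\sum_k|u_k|$.

In case (b), the bound $|\eta_j|\le\min(1,h/|z_j|)$ and \eqref{eq:adm} give $|Z_fW|\le C(\log n)^2n^{-1/10}W+\negl$. Negligible terms remain negligible after division by $H$. Apply \eqref{eq:ibp} to $W\Phi$, where $\Phi$ is $1$, $m_0$ or $u_k^3$. By \eqref{eq:err},
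\begin{equation}\label{eq:stein}
\big|\langle bu_k\Phi+Z_{f_k}\Phi\rangle\big|\le C\Lambda^{-3}\langle(1+m_1)|\Phi|\rangle+\Lambda^{-1}.
\end{equation}
In case (a) the left side is zero, so \eqref{eq:stein} holds there too.

\emph{Step 1: a deterministic bound.} Put $\eps=1+U+m_1$. The formula for $u_1$ and \eqref{eq:dom} give $m_0m_k=O(\eps)$ for $1\le k\le5$. The formulas for $u_2$ and $u_3$ then give
\[
m_1^2-m_0^2-\Lambda^2=O(\eps),\qquad m_1m_2=O(\eps).
\]
Thus $m_0^4\le m_0^2m_1^2+C\eps m_0^2$, which forces $m_0^2=O(\eps)$. Also $m_2^2\le|m_1m_2|=O(\eps)$. Using $u_4$ as well, we obtain
\begin{equation}\label{eq:m13}
m_1^2=\Lambda^2+O(\eps),\qquad 2m_1m_3=(1+\sigma^2)\Lambda^2+O(\eps).
\end{equation}
It follows that $|m_0|+m_1\le C(\Lambda+\sqrt U)$ and $\eps\le C(\Lambda+U)$. Moreover,
\begin{equation}\label{eq:Delta}
\Delta:=|m_0|+|m_1-\Lambda|+|m_2|+\Big|m_3-\frac{1+\sigma^2}2\Lambda\Big|\le\frac{C\eps}\Lambda\le C\Big(1+\frac U\Lambda\Big).
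\end{equation}
Indeed, if $\eps\le c\Lambda^2$ with $c$ small, then $\Lambda/2\le m_1\le2\Lambda$, and we divide the preceding relations by $m_1$. Otherwise each term of $\Delta$ is $O(\sqrt\eps)=O(\eps/\Lambda)$.

\emph{Step 2: moments.} Since $Z_f\eta_j=f(\eta_j)q_j$, we have $|Z_{f_k}m_l|\le C(1+m_1)$ for $0\le l\le5$. Hence $|Z_{f_k}u_k|\le C(\Lambda^2+U)$. Take $\Phi=u_k^3$ in \eqref{eq:stein} and sum over $k$:
\[
\langle U^4\rangle\le C\langle1+\Lambda^2U^2+\Lambda U^3+U^{7/2}\rangle .
\]
By H\"older's inequality, $\langle U^4\rangle\le C\Lambda^4$. So \eqref{eq:Delta} gives $\langle\Delta^4\rangle\le C$.

\emph{Step 3: the corrections.} From \eqref{eq:T},
\begin{align*}
u_2&=2\Lambda(m_1-\Lambda)+\tfrac12\kappa(1-\sigma^2)\Lambda+O(1+\Delta^2),\\
u_1m_0&=2\Lambda m_0^2+O(1+\Delta^3),\\
Z_{f_1}m_0&=m_3-m_1+O(1)=-\tfrac12(1-\sigma^2)\Lambda+O(1+\Delta).
\end{align*}
Use \eqref{eq:stein} with $k=2$, $\Phi=1$, and then with $k=1$, $\Phi=m_0$. This gives
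\[
\langle m_1\rangle=\Lambda-\frac{\kappa(1-\sigma^2)}4+O(1/\Lambda),\qquad
\langle m_0^2\rangle=\frac{1-\sigma^2}{4b}+O(1/\Lambda).
\]
Finally, apply \eqref{eq:ibp} with $f=\eta$ and $\Phi=W$. The errors are bounded as in \eqref{eq:stein}, so
\[
-h\eta(\alpha)\frac{\mathrm d}{\mathrm d\alpha}\log H=b\langle T_\eta\rangle+O(1/\Lambda)
=b\Lambda^2+(1-b)\Lambda+\frac{1-b\kappa^2}4(1-\sigma^2)+O(1/\Lambda).
\]
We have $b\kappa^2-1=4\gamma$, and $h\eta(\alpha)\frac{\mathrm d}{\mathrm d\alpha}=(1-\sigma^2)\Lambda\frac{\mathrm d}{\mathrm d\Lambda}$ in both models. This proves \eqref{eq:pressure}.
\end{proof}

\subsection{The circle: the probability of an empty arc}

\begin{proof}[Proof of Theorem \ref{thm:arc}]
First let $\delta=\pi-\alpha\le n^{-2}$. All points then lie on an arc of length $2\delta$, where chords and distances agree up to a factor $1+O(\delta^2)$. Selberg's integral and the value of $Z_n$ give
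\[
\log D_n(\alpha)=\big(bn^2+(1-b)n\big)\log(2\delta)-n\log(2\pi)+3\mathsf A_n-\mathsf B_n+O(n^{-2}),
\]
where $\mathsf A_n=\sum_{j=0}^{n-1}\log\Gamma(1+jb)$ and $\mathsf B_n=\sum_{j=n-1}^{2n-2}\log\Gamma(2+jb)$. Binet's formula reads
\[
\log\Gamma(1+x)=\Big(x+\frac12\Big)\log x-x+\frac{\log(2\pi)}2+\frac1{12x}
+\int_0^\infty\Big(\frac1{e^t-1}-\frac1t+\frac12-\frac t{12}\Big)\frac{e^{-xt}}t\dd t .
\]
Sum it over $x=jb$, using Stirling's formula and
\[
\sum_{j\le n}j\log j=\Big(\frac{n^2}2+\frac n2+\frac1{12}\Big)\log n-\frac{n^2}4+\frac1{12}-\zeta'(-1)+O(1/n).
\]
The result is
\begin{equation}\label{eq:An}
\mathsf A_n=\frac{bn^2}2\log(bn)-\frac{3bn^2}4+\frac{1-b}2n\big(\log(bn)-1\big)+\frac n2\log(2\pi)+\frac\gamma3\log n+a_\beta+O(1/n).
\end{equation}
Next, $\mathsf B_n=\mathsf A_{2n-1}-\mathsf A_{n-1}+\sum_{j=n-1}^{2n-2}\log(1+jb)$. Stirling's formula turns this into
\[
\mathsf B_n=\mathsf A_{2n}-\mathsf A_n+(1-b)n\big(\log(bn)-1\big)+\big(2(1-b)n+4\gamma+1\big)\log2+O(1/n).
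\]
Combining these expansions,
\[
\log D_n(\alpha)=bn^2\log\frac\delta2+(b-1)n\log\frac4\delta+\gamma\log n+c_\beta+O(1/n).
\]
This is \eqref{eq:arc} for $\delta\le n^{-2}$.

For smaller $\alpha$, use case (a) of Proposition~\ref{prop:pressure}, where $H=2\pi D_n(\alpha)$:
\[
\frac{\mathrm d}{\mathrm d\sigma}\log D_n=-\frac{bn^2\sigma}{1-\sigma^2}+\frac{(b-1)n}{1-\sigma^2}+\frac\gamma\sigma+O\Big(\frac1{n\sigma^2(1-\sigma^2)}\Big).
\]
The explicit terms are the derivative of the main terms of \eqref{eq:arc}. The integral of the error from $\sigma$ to $\cos(n^{-2}/2)$ is $O(1/(n\sigma)+(\log n)/n)$. This proves \eqref{eq:arc}. For the statement about $\Sine$, fix $\Lambda=n\sigma$, let $n\to\infty$ and use (I3).
\end{proof}

\subsection{The Poisson limit}
Put $\Psi(\Lambda)=\frac{\pi b}2\Lambda e^{\mathcal E(\Lambda)}$. We first compute the intensity of large gaps under a tilted law.

\begin{lem}\label{lem:intensity}
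Let $W=w_E(x)F(x,\lambda)$ be admissible. Suppose that there is a random variable $F_*(\lambda)\in[0,1]$ with
\[
\E F_*\ge c>0,\qquad \E\int w_E(x)|F(x,\lambda)-F_*(\lambda)|\dd x=o(d_n).
\]
Then, uniformly for $c\sqrt{\log n}\le\Lambda\le C\sqrt{\log n}$,
\begin{align}
H&=(1+o(1))\,e^{\mathcal E(\Lambda)}\,\E F_*\int w_E,\label{eq:H}\\
\E\sum_iW(\lambda_i,\lambda)\one_{g_i>2\alpha}&=(1+o(1))\,n\rho(E)\Psi(\Lambda)\,\E F_*\int w_E.\label{eq:int}
\end{align}
\end{lem}

\begin{proof}
Fix $\Lambda_0\ge1$. By Lemma~\ref{lem:lln} and Theorem~\ref{thm:arc}, the relation
\[
\log H=\log\Big(\E F_*\int w_E\Big)+\mathcal E(\Lambda)+O(1/\Lambda_0)+o(1)
\]
holds at $\Lambda=\Lambda_0$. Integrating \eqref{eq:pressure}, in which $\sigma=O((\log n)/n)$, extends it to larger $\Lambda$ as long as $H\ge n^{-A}$. Take $A=bC^2+1$. The relation itself then prevents the continuous function $H$ from reaching $n^{-A}$ for $\Lambda\le C\sqrt{\log n}$. Letting $n\to\infty$ and then $\Lambda_0\to\infty$ proves \eqref{eq:H}.

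Next, take $W=w_E$ and $\Lambda=\log n$. Here $H$ is negligible: if $H\ge n^{-A}$, then integrating \eqref{eq:pressure} over $[1,\log n]$ gives $H\le e^{-c(\log n)^2}$, a contradiction for large $n$. An empty interval longer than $(\log n)^2/n$ that meets $[E-d_n/4,E+d_n/4]$ forces $\int w_E\one_\Omega\dd x\ge c/n$. So, off an event of negligible probability, no such interval meets a given compact subset of the bulk.

Return to the general weight. Integrating over $x$ first, we get
\[
-\frac{\mathrm dH}{\mathrm d\alpha}=\E\sum_i\big(W(\lambda_i+\alpha,\lambda)+W(\lambda_{i+1}-\alpha,\lambda)\big)\one_{g_i>2\alpha}+\negl .
\]
When $g_i\le(\log n)^2/n$, \eqref{eq:adm} and Gr\"onwall's inequality show that both values of $W$ equal $(1+o(1))W(\lambda_i,\lambda)+\negl$. By \eqref{eq:pressure}, the left side is $(1+o(1))\pi n\rho(E)b\Lambda H$. This proves \eqref{eq:int}.
\end{proof}

Theorems \ref{thm:largeC} and \ref{thm:largeL} follow from a statement in which the threshold depends on the position. Let $I$ be either $\TT$ or a compact interval of the bulk with nonempty interior.

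\begin{theorem}\label{thm:general}
Let $\tau=\tau_n:I\to\RR$ satisfy $c\sqrt{\log n}\le\tau\le C\sqrt{\log n}$ and have Lipschitz constant $O(\sqrt{\log n})$. Suppose that the measures $\mu_n(\mathrm dx)=n\rho(x)\Psi(\tau(x))\dd x$ on $I$ converge weakly to a finite measure $\mu$. Put
\[
y_i=b\,\tau(\lambda_i)\Big(\frac\pi2n\rho(\lambda_i)g_i-\tau(\lambda_i)\Big).
\]
Then $\sum_{\lambda_i\in I}\delta_{(\lambda_i,y_i)}$ converges to the Poisson process on $I\times(-\infty,\infty]$ with intensity $\mu(\mathrm dx)\,e^{-y}\dd y$.
\end{theorem}

Extend $\tau$ by constants beyond the endpoints of $I$. The logarithm of the density of $\mu_n$ has Lipschitz constant $O(\log n)$, and $\mu_n(I)$ is bounded. Hence, within distance $1/\log n$ of $I$,
\begin{equation}\label{eq:taulow}
n\rho\,\Psi(\tau)\le C\log n,\qquad \tfrac12b\tau^2\ge(1-o(1))\log n .
\end{equation}
Let $\ell=n^{-7/8}$. We need the following lemma, which is proved in the last subsection.

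\begin{lem}\label{lem:pairs}
Fix $y_0\in\RR$. In the setting of Theorem~\ref{thm:general}, the expected number of pairs $i\ne j$ with $\lambda_i,\lambda_j\in I$, $y_i,y_j>y_0$ and $|\lambda_i-\lambda_j|\le2\ell$ tends to $0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\emph{Step 1: first moments.} Let $F\in[0,1]$ and $F_*$ satisfy the hypotheses of Lemma~\ref{lem:intensity} uniformly for $E$ near $I$, and fix $y$. For $|\lambda_i-E|\le d_n$, the condition $y_i>y$ lies between two conditions of the form $g_i>2\alpha$, with
\[
\Lambda=\tau(E)+\frac y{b\tau(E)}+O\big(d_n\sqrt{\log n}\big).
\]
For such $\Lambda$ we have $\Psi(\Lambda)=(1+o(1))e^{-y}\Psi(\tau(E))$. So \eqref{eq:int} gives
\[
\E\sum_iw_E(\lambda_i)F(\lambda_i,\lambda)\one_{y_i>y}=(1+o(1))\,e^{-y}\,n\rho(E)\Psi(\tau(E))\,\E F_*\int w_E .
\]
Take $F=1$ and use \eqref{eq:taulow}. The expected number of $i$ with $y_i>y$ and $\lambda_i$ within $d_n$ of $\partial I$ is then $O(d_n\log n)=o(1)$. Now multiply the display by a continuous function $a(E)$, integrate over $E\in I$ and divide by $\int w_E$. We obtain
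\begin{equation}\label{eq:first}
\E\sum_{\lambda_i\in I}a(\lambda_i)F(\lambda_i,\lambda)\one_{y_i>y}=e^{-y}\,\E F_*\int a\dd\mu+o(1).
\end{equation}
In particular, the number of $i$ with $\lambda_i\in I$ and $y_i>y$ has bounded mean.

\emph{Step 2: test functions.} By this bound and uniform approximation, it suffices to treat the Laplace functional of $\varphi(x,y)=\chi(y-y_0)\psi(x,y)$, where $\psi$ is positive, Lipschitz, and independent of $y$ for large $y$. By Step 1, we may also cut off near $\partial I$. Put
\[
\varphi_i=\chi\big(\operatorname{dist}(\lambda_i,I^c)/d_n\big)\,\varphi(\lambda_i,y_i),\qquad S=\sum_i\varphi_i,\qquad
S_x=\sum_i\varphi_i\,\chi\big(|\lambda_i-x|/\ell-1\big),
\]
omitting the first cutoff if $I=\TT$. For $t\in[0,1]$, let $F=e^{-tS_x}$ and $F_*=e^{-tS}$.

We check the hypotheses of Lemma~\ref{lem:intensity}. Jensen's inequality gives $\E F_*\ge c$. We have $F=F_*$ unless $x$ is within $2\ell$ of some $\lambda_i$ with $\varphi_i>0$. Hence $\E\int|F-F_*|\dd x=O(\ell)=o(d_n)$.

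For admissibility, let $s_i$ be the $i$th summand of $S_x$. By \eqref{eq:chi}, up to negligible terms,
\[
|\partial_xs_i|\le\ell^{-1}(\log n)^4s_i,\qquad|\partial_{\lambda_i}s_i|+|\partial_{\lambda_{i+1}}s_i|\le n(\log n)^Cs_i .
\]
These derivatives vanish unless $|\lambda_i-x|\ge\ell$. The derivative in $\lambda_{i+1}$ also vanishes when $y_i$ is large, so it vanishes unless $|\lambda_{i+1}-x|\ge\ell/2$. The left side of \eqref{eq:adm}, evaluated for $F$, is therefore at most
\[
\ell^{-1}(\log n)^C\,tS_xe^{-tS_x}+\negl .
\]
Since $se^{-s}\le(\log n)^2e^{-s}+\negl$ for $s\ge0$, and $\ell^{-1}=n^{7/8}$, the weight $w_EF$ is admissible.

\emph{Step 3: conclusion.} We have $S=\varphi_i+S_{\lambda_i}$ unless some $j\ne i$ has $\varphi_j>0$ and $|\lambda_j-\lambda_i|\le2\ell$. By Lemma~\ref{lem:pairs}, and then by \eqref{eq:first} applied to all $a$ and $y$,
\[
\E[Se^{-tS}]=\E\sum_i\varphi_ie^{-t\varphi_i}F(\lambda_i,\lambda)+o(1)
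=\E[e^{-tS}]\iint\varphi e^{-t\varphi}e^{-y}\,\mu(\mathrm dx)\dd y+o(1).
\]
Lemma~\ref{lem:poisson} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:largeC} and \ref{thm:largeL}]
On the circle take $I=\TT$, so that $\Theta_n=1$. In all cases $c/\log n\le\Theta_n\le1$, because $\rho$ is Lipschitz on $I$. Put
\[
r=\sqrt{\frac{2\log n}b},\qquad\tau_*=\frac{\omega_n+\log\Theta_n}{br},\qquad R(x)=\frac{\rho(x)}{\rho_*},\qquad\tau=\tau_*R .
\]
Note that $br=\sqrt{\beta\log n}$. Completing the square gives
\[
\log\Psi(s)=-\frac b2\Big(s-\frac{b-1}b\Big)^2+(1+\gamma)\log s+c_\beta+\log\frac{\pi b}2+\frac{(b-1)^2}{2b}.
\]
By the definition of $\omega_n$, it follows that $n\Theta_n\Psi(\tau_*)\to1$. Moreover,
\[
\frac{\Psi(\tau_*R)}{\Psi(\tau_*)}=R^{1+\gamma}\exp\Big(-(R^2-1)\big(\log n+O(\sqrt{\log n})\big)\Big).
\]
Where $R-1\le(\log n)^{-2/3}$, this ratio is $(1+o(1))n^{1-R^2}$. Elsewhere, both the ratio and $n^{1-R^2}$ are $O(e^{-(\log n)^{1/3}})=o(\Theta_n)$. So $\mu_n(I)\to1$, and every limit point $\mu$ of $(\mu_n)$ is a probability measure carried by $\{R=1\}$. On the circle, $\mu$ is uniform.

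Apply Theorem~\ref{thm:general} along any subsequence on which $\mu_n$ converges. Since $Y_i=y_i\,r/(\tau_*R(\lambda_i)^2)$ and $r/\tau_*\to1$, both theorems follow.
\end{proof}

\subsection{Two large gaps close to each other}
Lemma~\ref{lem:pairs} takes the place of the negative correlation inequality used in \cite{BB} for $\beta=2$. A lower bound on the left side of \eqref{eq:pressure} is enough for it. We get one from a vector field whose boundary terms at the second gap have a sign.

\begin{proof}[Proof of Lemma \ref{lem:pairs}]
Fix $E\in I$, and let $a$ be the half-length for which $\Lambda$ equals $\Lambda_1=\tau(E)-1$. For $2a\le v\le3\ell$ and $0\le\alpha\le a$, put
\[
H_v(\alpha)=\int w_E(x)\,\Prob\big(\text{no point in }(x-\alpha,x+\alpha)\cup(x+v-a,x+v+a)\big)\dd x .
\]
For $\alpha<a$, integrate by parts on the corresponding domain, with $\Phi=w_E$ and $f=\eta q+2\eta-\theta$. Choose the constant $\theta\in[0,3]$ so that $f$ vanishes at $z=v+a$. The right side of \eqref{eq:ibp} acquires the additional terms
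\[
hf(\eta(v+a))P_\Phi(v+a)-hf(\eta(v-a))P_\Phi(v-a).
\]
Their sum is nonpositive, because $f$ is increasing in $\eta$ and $\eta$ is decreasing on $[v-a,v+a]$. Since $|f|\le6$, the terms at $\pm\alpha$ total at most $-6h\,\mathrm dH_v/\mathrm d\alpha$.

On the other hand, \eqref{eq:T} and \eqref{eq:dom} give
\[
T_f\ge m_1^2-2|m_0|m_1+2m_0^2+2\Lambda^2-Cm_1\ge\tfrac12m_1^2+2\Lambda^2-Cm_1 .
\]
Together with \eqref{eq:err} and the admissibility of $w_E$, this yields
\[
-6h\frac{\mathrm dH_v}{\mathrm d\alpha}\ge(2b\Lambda^2-C)H_v-\negl .
\]
Thus $-\mathrm dH_v/\mathrm d\Lambda\ge\frac14b\Lambda H_v-\negl$ once $\Lambda$ exceeds a constant. Integrating,
\[
H_v(a)\le Ce^{-b\Lambda_1^2/8}H_v(0)+\negl .
\]
By \eqref{eq:taulow}, the exponential is at most $n^{-1/4+o(1)}$. By \eqref{eq:H} for the weight $w_{E+v}$, and \eqref{eq:taulow} again, $H_v(0)\le n^{-1+o(1)}$. Hence $H_v(a)\le n^{-5/4+o(1)}$, uniformly in $v$ and $E$.

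Now consider a pair as in the statement, with $|\lambda_i-E|\le d_n/2$ and $0<\lambda_j-\lambda_i\le2\ell$. For large $n$, both gaps are longer than $2a+c/n$. The two intervals in the definition of $H_v(a)$ are therefore empty whenever
\[
x\in\lambda_i+a+[0,c/n],\qquad x+v\in\lambda_j+a+[0,c/n].
\]
This set of $(x,v)$ has area $c^2/n^2$, and on it $2a\le v\le3\ell$ and $w_E(x)\ge\chi(1/4)$. Different pairs give disjoint sets. The expected number of such pairs is thus at most
\[
Cn^2\int_{2a}^{3\ell}H_v(a)\dd v\le n^{2-7/8-5/4+o(1)}=n^{-1/8+o(1)} .
\]
Summing over $O(1/d_n)$ values of $E$ covers $I$ and proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, \emph{Comm. Math. Phys.} \textbf{338} (2015).

\bibitem{BB} G. Ben Arous and P. Bourgade, Extreme gaps between eigenvalues of random matrices, \emph{Ann. Probab.} \textbf{41} (2013).

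\bibitem{BG} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, \emph{Comm. Math. Phys.} \textbf{317} (2013).

\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} \textbf{24} (2022).

\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, Edge universality of beta ensembles, \emph{Comm. Math. Phys.} \textbf{332} (2014).

\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} \textbf{390} (2022).

\bibitem{Cha} C. Charlier, Largest gaps between bulk eigenvalues of unitary-invariant random Hermitian matrices, arXiv:2602.07524.

\bibitem{CJV} K. Courteaut, K. Johansson and F. Viklund, Planar Coulomb gas on a Jordan arc at any temperature, arXiv:2504.19887.

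\bibitem{DIKZ} P. Deift, A. Its, I. Krasovsky and X. Zhou, The Widom--Dyson constant for the gap probability in random matrix theory, \emph{J. Comput. Appl. Math.} \textbf{202} (2007).

\bibitem{Eh1} T. Ehrhardt, Dyson's constant in the asymptotics of the Fredholm determinant of the sine kernel, \emph{Comm. Math. Phys.} \textbf{262} (2006).

\bibitem{Eh2} T. Ehrhardt, Dyson's constants in the asymptotics of the determinants of Wiener--Hopf--Hankel operators with the sine kernel, \emph{Comm. Math. Phys.} \textbf{272} (2007).

\bibitem{EHL} M. Erbar, M. Huesmann and T. Lebl\'e, The one-dimensional log-gas free energy has a unique minimizer, \emph{Comm. Pure Appl. Math.} \textbf{74} (2021).

\bibitem{FLY} R. Feng, J. Li and D. Yao, Small gaps of GSE, preprint (2024).

\bibitem{FTW} R. Feng, G. Tian and D. Wei, Small gaps of GOE, \emph{Geom. Funct. Anal.} \textbf{29} (2019).

\bibitem{FW1} R. Feng and D. Wei, Small gaps of circular $\beta$-ensemble, \emph{Ann. Probab.} \textbf{49} (2021).

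\bibitem{FW2} R. Feng and D. Wei, Large gaps of CUE and GUE, \emph{Ann. Probab.} \textbf{53} (2025).

\bibitem{FG} A. Figalli and A. Guionnet, Universality in several-matrix models via approximate transport maps, \emph{Acta Math.} \textbf{217} (2016).

\bibitem{For} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton Univ. Press, 2010.

\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, \emph{Duke Math. J.} \textbf{146} (2009).

\bibitem{Kra} I. V. Krasovsky, Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle, \emph{Int. Math. Res. Not.} (2004).

\bibitem{LLM} B. Landon, P. Lopatto and J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, \emph{Ann. Probab.} \textbf{48} (2020); arXiv:1812.10022.

\bibitem{Nak} F. Nakano, Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble, \emph{J. Stat. Phys.} \textbf{156} (2014).

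\bibitem{Sos} A. Soshnikov, Statistics of extreme spacing in determinantal random point processes, \emph{Mosc. Math. J.} \textbf{5} (2005).

\bibitem{VV1} B. Valk\'o and B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, \emph{Invent. Math.} \textbf{177} (2009).

\bibitem{VV2} B. Valk\'o and B. Vir\'ag, Large gaps between random eigenvalues, \emph{Ann. Probab.} \textbf{38} (2010).

\bibitem{Vin} J. Vinson, \emph{Closest spacing of eigenvalues}, Ph.D. thesis, Princeton University, 2001.

\end{thebibliography}
\end{document}
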